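\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{example}[thm]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dv}{\underline{\dim}\,}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
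\newcommand{\head}[1]{\par\vspace{0.2in}\noindent{\bf #1}}

\title{Real elements of the dual canonical basis come from rigid modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every real element of the dual canonical basis comes from a rigid module over the preprojective algebra, as conjectured by Geiss and Schr\"oer, in types $ADE$ and for all quantum unipotent subgroups of symmetric Kac--Moody type.
\end{abstract}

\head{Cartan data and algebras $R(\nu)$.}
Let $\Gamma$ be a finite graph without loops, with vertex set $I$ and with $d_{ij}$ edges joining $i$ and $j$. It determines the symmetric Cartan datum $i\cdot i=2$, $i\cdot j=-d_{ij}$, and a Kac--Moody algebra with positive part $\mathfrak n$.

Let $R(\nu)$, $\nu\in\N[I]$, be the graded algebras of Khovanov--Lauda \cite{KL1,KL2} and Rouquier \cite{Rou}, over a field of characteristic zero. We take the double crossing of strands labelled $i\ne j$ to be $\pm(u_1-u_2)^{d_{ij}}$, where $u_1,u_2$ are the dots and the signs come from an orientation of $\Gamma$. When there are no multiple edges, this is the algebra $R_\tau(\nu)$ of \cite{KL2} with all $\tau_{ij}=1$. Modules are graded and finite-dimensional, and isomorphisms are understood up to a grading shift.

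Write $M\circ N$ for the induction product. By the categorification theorem of \cite{KL2} (see \cite{Rou} for our choice of polynomials), the Grothendieck ring of these modules is the graded dual of the integral form of one half of the quantum group. The simple modules give the dual canonical basis \cite{Rou,VV}. At $q=1$ the class $[M]$ becomes the character $\ch M$, an element of the commutative ring $U(\mathfrak n)^*$, the graded dual of $U(\mathfrak n)$.

Two simple modules \emph{commute} if their product is simple. A simple module $M$ is \emph{real} if it commutes with itself, that is, if $[M]^2$ lies in the dual canonical basis up to a power of $q$. Leclerc \cite{Lec} found the first basis elements in finite type which are not real.

For simple $M$ and $N$, let $\Lambda(M,N)$ be the degree of the renormalized $R$-matrix $M\circ N\to N\circ M$. If one of the two modules is real, then $M\circ N$ has a simple head $M\nabla N$. We recall the following from \cite[Sections 3.1, 3.2 and Theorem 4.1.1]{KKKO}.

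\begin{prop}\label{p-lambda}
A product of pairwise commuting real modules is simple and real, and $\Lambda$ is additive in each argument on such products. Let $L,M,N$ be real, and let $S$ be a composition factor of $M\circ N$.
\begin{itemize}
\item[(a)] $\Lambda(S,L)\le\Lambda(M,L)+\Lambda(N,L)$. Equality holds if $S=M\nabla N$ and $L$ commutes with $N$.
\item[(b)] $\Lambda(L,S)\le\Lambda(L,M)+\Lambda(L,N)$. Equality holds if $S=N\nabla M$ and $L$ commutes with $N$.
\item[(c)] The modules $M\nabla N$ and $N\nabla M$ have multiplicity one in $M\circ N$, and
\begin{align*}
\Lambda(M,S)&<\Lambda(M,M\nabla N)&&\text{if } S\not\cong M\nabla N,\\
\Lambda(S,M)&<\Lambda(N\nabla M,M)&&\text{if } S\not\cong N\nabla M.
\end{align*}
\end{itemize}
\end{prop}

The strict inequalities in (c) are what we gain by replacing basis elements with graded modules.

\head{Preprojective algebras.}
Let $\Pi$ be the preprojective algebra of $\Gamma$ over $\C$. A finite-dimensional nilpotent $\Pi$-module $X$ defines $\varphi_X\in U(\mathfrak n)^*$, whose value on a monomial is the Euler characteristic of the variety of composition series of $X$ of the corresponding type. One has $\varphi_X\varphi_Y=\varphi_{X\oplus Y}$. For an irreducible component $Z$ of a variety of nilpotent modules, put $\rho_Z=\varphi_X$ with $X$ generic in $Z$. The elements $\rho_Z$ form the dual semicanonical basis \cite{Lus,GLS1}. A module $X$ is \emph{rigid} if $\Ext^1_\Pi(X,X)=0$. Its orbit is then open, so $\varphi_X$ belongs to this basis.

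Both the simple $R(\nu)$-modules and the components $Z$ are indexed by the crystal $B(\infty)$ \cite{LV,KS}. Denote by $Z_M$ the component with the same label as $M$. In either basis the label is determined by the string parameters, and these are read off from the element of $U(\mathfrak n)^*$ itself. Hence $\ch M=\rho_Z$ implies $Z=Z_M$.

Geiss and Schr\"oer \cite[Conjecture 5.3]{GS} proposed a criterion, in terms of $\Ext^1_\Pi$, for a product of two dual canonical basis elements to lie in the basis. For equal factors it says that \emph{$M$ is real if and only if $Z_M$ contains a rigid module}; see also \cite{LM}. We prove the implication from real to rigid in Theorem~\ref{t-main}. It was known in types $A_n$ with $n\le4$, where all components contain rigid modules \cite{GLS1}, and for regular multisegments in type $A$ \cite{LM}. By recent work of Sakamoto \cite{Sak}, it also holds when the cluster algebra described next is of acyclic type.

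\head{Seeds.}
Fix an element $w$ of the Weyl group and a reduced word for it, of length $r$. Let $A_w$ be the quantum unipotent subgroup attached to $w$, with $q^{1/2}$ adjoined, and let $\cR_w$ be the monoidal category of modules which categorifies it \cite{KKKO}. If $\Gamma$ is a Dynkin diagram and $w$ is the longest element, then $\cR_w$ contains all modules.

The ring $A_w$ is a quantum cluster algebra \cite{GLS4,KKKO}. A seed consists of variables $x_1,\dots,x_r$, of which the first $n$ are mutable, and an $r\times n$ exchange matrix $B=(b_{jk})$. Write $x^m$, $m\in\Z^r$, for the normalized Laurent monomials. Let $\bar m\in\Z^n$ consist of the first $n$ coordinates of $m$. For $\theta\in\R^n$ and $e\in\Z^n$ put
$$\pair\theta e=\sum_{k=1}^n\theta_ke_k,\qquad \pair me=\pair{\bar m}e,\qquad |e|=\sum_{k=1}^ne_k .$$

\begin{prop}\label{p-monoidal}
In every seed the following hold.
\begin{itemize}
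\item[(a)] \cite[Theorem 11.2.3]{KKKO} Up to powers of $q^{1/2}$, the $x_k$ are the classes of pairwise commuting real modules $L_k\in\cR_w$. The matrix $\Lambda(L_j,L_k)$ defines a skew form $\lambda$ on $\Z^r$ such that
$$x^mx^{m'}=q^{-\lambda(m,m')/2}x^{m+m'},\qquad \lambda(m,Be)=2\kappa\pair me .$$
Here $\kappa=\pm1$ does not depend on the seed.
\item[(b)] \cite{KK} The exponents in the Laurent expansion of a simple module of $\cR_w$ lie in a single coset of $B\Z^n$.
\end{itemize}
\end{prop}

In particular, $B$ is injective. For $a\in\N^r$, let $L^a$ be the real module whose class is proportional to $x^a$. If $M$ is simple and $a$ is large, then $[M]x^a$ is a polynomial. The composition factors of $M\circ L^a$ are therefore the modules $L^{a+m}$, with $m$ running over the exponents of $[M]$. This also shows that $[M]$ has nonnegative Laurent coefficients.

At $q=1$ the same cluster algebra is described by a subcategory $\cC_w$ of nilpotent $\Pi$-modules \cite{BIRSc,GLS2}. It is a Frobenius category, and its stable category is $2$-Calabi--Yau with suspension $\Sigma$. The seeds correspond to the cluster-tilting modules $T=T_1\oplus\dots\oplus T_r$ which are \emph{reachable} by mutations from the initial one, the module attached to the reduced word. We have $x_k=\varphi_{T_k}$. The summands $T_{n+1},\dots,T_r$ are the indecomposable projective-injective objects, and the quiver of $\End(T)$ has no loops. The specialization of $A_w$ has a basis formed by those $\rho_Z$ for which the generic module of $Z$ lies in $\cC_w$.

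For reachable $T$, let $J=\underline{\End}(T)^{\rm op}$, and let $H=\underline{\Hom}(T,-)$ be the functor to $J$-modules. Each $X\in\cC_w$ fits into an exact sequence $0\to T^1\to T^0\to X\to0$ with $T^0,T^1\in\operatorname{add}T$. Its \emph{index} is $g(X)=[T^0]-[T^1]\in\Z^r$.

\begin{prop}\label{p-additive}
Let $T$ be reachable, let $X,Y\in\cC_w$, and let $V$ be a $J$-module. Then
\begin{align}
\varphi_X&=\sum_e\chi\big(\Gr_e(H\Sigma X)\big)\,x^{g(X)+Be},\label{e-cc}\\
\pair{g(X)+B\,\dv H\Sigma X}{e}&=-\pair{g(\Sigma X)}{e}\qquad(e\in\Z^n),\label{e-coindex}\\
\pair{g(X)}{\dv V}&=\dim\Hom(HX,V)-\dim\Hom(V,H\Sigma X),\label{e-ar}\\
\dim\Ext^1_\Pi(X,Y)&=\dim\Hom(HX,H\Sigma Y)\notag\\
&\qquad+\dim\Hom(HY,H\Sigma X).\label{e-ext}
\end{align}
Here $\Gr_e$ is the variety of submodules of dimension vector $e$.
\end{prop}

Formula \eqref{e-cc} is from \cite{GLS3,FK}, and \eqref{e-coindex} and \eqref{e-ext} are from \cite{Pal}. Formula \eqref{e-ar} is the Auslander--Reiten formula for the projective presentation $HT^1\to HT^0$ of $HX$, whose image under the Nakayama functor has kernel $H\Sigma X$. Replacing every $B$ by $-B$ does not change the cluster algebra. We choose the sign for which \eqref{e-cc} holds, and this fixes $\kappa$.

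\head{Computations with real and rigid modules.}
Call a Laurent polynomial in a given seed \emph{tight} if it has exponents $g$ and $g^*$ with these two properties:
\begin{itemize}
\item each exponent other than $g$ equals $g+Be$, with $e\in\N^n$ and $\pair ge<0$;
\item each exponent other than $g^*$ equals $g^*-Be$, with $e\in\N^n$ and $\pair{g^*}e<0$.
\end{itemize}
We call $g$ its \emph{degree}. The definition applies both for generic $q$ and at $q=1$.

\begin{example}
Let $J$ be the path algebra of the Kronecker quiver $2\rightrightarrows1$. Suppose first that $H\Sigma X$ is indecomposable of dimension vector $(2,1)$. Then $\bar g=(-2,3)$, and the nonzero $e$ in \eqref{e-cc} are $(1,0)$, $(2,0)$ and $(2,1)$. They pair with $g$ to $-2$, $-4$ and $-1$. If instead $H\Sigma X$ is indecomposable of dimension vector $(1,1)$, then $\bar g=(-1,1)$. The vector $e=(1,1)$ pairs with it to zero, so $\varphi_X$ is not tight.
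\end{example}

\begin{lem}\label{l-real}
If $M\in\cR_w$ is real, then $[M]$ and $\ch M$ are tight in every seed. The coefficients of $\ch M$ at $g$ and $g^*$ equal $1$.
\end{lem}

\begin{proof}
Take $a$ large, and define exponents $h,h'$ of $[M]$ by $M\nabla L^a\cong L^{a+h}$ and $L^a\nabla M\cong L^{a+h'}$. Apply Proposition~\ref{p-lambda} with $N=L^a$ and $L=L^b$, where $b\in\N^r$. The equalities in (a) and (b) give
$$\Lambda(M,L^b)=\lambda(h,b),\qquad \Lambda(L^b,M)=\lambda(b,h').$$
Let $m$ be an exponent of $[M]$ and put $S=L^{a+m}$. The inequalities in (a) and (b) become
$$\lambda(m-h,b)\le0,\qquad \lambda(b,m-h')\le0\qquad\text{for all }b\in\N^r,$$
and those in (c) become
$$\lambda(h,m-h)<0\quad\text{if }m\ne h,\qquad \lambda(m-h',h')<0\quad\text{if }m\ne h'.$$
By Proposition~\ref{p-monoidal}(b) we can write $m=h+\kappa Be=h'-\kappa Be'$ with $e,e'\in\Z^n$. The first two inequalities say that $e,e'\in\N^n$. The last two say that $\pair he<0$ if $e\ne0$, and that $\pair{h'}{e'}<0$ if $e'\ne0$. Take $(g,g^*)=(h,h')$ if $\kappa=1$, and $(g,g^*)=(h',h)$ if $\kappa=-1$.

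The coefficients of $[M]$ are nonnegative, so $\ch M$ has the same exponents. The last assertion is the multiplicity one statement in (c).
\end{proof}

The exponents $h$ and $h'$ were introduced by Kashiwara and Kim \cite{KK}. The relation between $\Lambda$ and the exponents of cluster monomials is studied in \cite{Cao,CFM}.

\begin{lem}\label{l-rigid}
Let $X\in\cC_w$ be rigid. In every seed, $g(X)$ is negative on the nonzero submodules of $H\Sigma X$ and positive on the nonzero quotients of $HX$. Moreover, $\varphi_X$ is tight of degree $g(X)$.
\end{lem}

\begin{proof}
By \eqref{e-ext}, $\Hom(HX,H\Sigma X)=0$. So the first term on the right of \eqref{e-ar} vanishes when $V$ is a submodule of $H\Sigma X$, and the second vanishes when $V$ is a quotient of $HX$. This proves the first assertion. With \eqref{e-cc} it gives the condition at $g=g(X)$. The condition at $g^*=g+B\,\dv H\Sigma X$ follows from \eqref{e-coindex} and the first assertion for the rigid module $\Sigma X$.
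\end{proof}

\head{Cones and the quantum dilogarithm.}
From now on $T$, $J$, $B$, $x^m$ and $g(X)$ refer to the initial seed. For $\theta\in\R^n$, call a module $V$ \emph{$\theta$-semistable} if $\pair\theta{\dv V}=0$ and $\pair\theta{\dv V'}\le0$ for all submodules $V'$. These modules form an abelian category closed under extensions.

Let $U\in\cC_w$ be a cluster-tilting module, reachable or not. The vectors $\bar g(U_k)$, for its $n$ nonprojective indecomposable summands $U_k$, form a basis of $\Z^n$. Denote by $C(U)$ the closed cone they span. By \cite[Section 4]{AIR}, these are exactly the cones of the two-term silting complexes over $J$.

\begin{prop}\label{p-cones}
\begin{itemize}
\item[(a)] There are no nonzero $\theta$-semistable $J$-modules for $\theta$ in the interior of $C(U)$. Conversely, a nonempty connected open subset of $\R^n$ on which there are no nonzero semistable $J$-modules lies in some $C(U)$.
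\item[(b)] Let $U,U'$ be reachable and related by a mutation. Let $\theta$ lie in the relative interior of the common facet of their cones. Then the $\theta$-semistable $J$-modules are the sums of copies of a single module $S$. It satisfies $\End(S)=\C$ and $\Ext^1_J(S,S)=0$, and $\dv S$ is a primitive vector normal to the facet.
\end{itemize}
\end{prop}

\begin{proof}
Part (a) is Asai's description of the chambers \cite[Theorem 3.17]{As}; its first half is also in \cite{BST}.

For (b), suppose that $U$ is the one of the two modules which corresponds to the Bongartz completion of their common part, and let $U_k$ be the exchanged summand. By \cite{BST,Ja}, the functor $\Hom_J(HU,-)$ identifies the semistable modules with the modules over the quotient of $\End_J(HU)$ by the idempotents of the common summands. This algebra is a nonzero quotient of $\End(U)$ supported at the vertex $k$. There is no loop at $k$, so it equals $\C$. Thus the category is semisimple with one simple object $S$. This object is a quotient of $HU_k$ and satisfies $\dim\Hom(HU_k,S)=1$. Formulas \eqref{e-ar} and \eqref{e-ext} give $\pair{g(U_k)}{\dv S}=1$, so $\dv S$ is primitive. The category is the same for all $\theta$ in the relative interior of the facet, so $\dv S$ is normal to the facet.
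\end{proof}

Put $v=q^{-\kappa}$ and $y^e=x^{Be}$, so that
$$x^my^e=v^{\pair me}x^{m+Be}=v^{2\pair me}y^ex^m .$$
We use formal series $\sum_{e\in\N^n}a_ey^e$ over the ring $\Z[v^{\pm1},(v^{2k}-1)^{-1}:k\ge1]$. Given $\theta\in\R^n$, a series $P$ with constant term $1$ has a unique factorization
\begin{equation}\label{e-factor}
P=P^-_\theta P^0_\theta P^+_\theta
\end{equation}
into series with constant term $1$ whose other terms satisfy $\pair\theta e<0$, $\pair\theta e=0$ and $\pair\theta e>0$, respectively. This follows by induction on $|e|$, since each nonzero $e$ is allowed in exactly one factor. No division occurs, so the factorization commutes with specializing $v$. It is the device by which Kontsevich and Soibelman \cite{KoSo} construct wall-crossing structures.

The quantum dilogarithm is
$$\E(z)=\sum_{k\ge0}\frac{v^{k^2}z^k}{(v^{2k}-1)(v^{2k}-v^2)\cdots(v^{2k}-v^{2k-2})}.$$
It satisfies $\E(v^2z)=(1+vz)\E(z)$. Hence, for nonzero $c\in\N^n$ and $\sigma=\pm1$,
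\begin{equation}\label{e-step}
\E(y^c)^{\sigma}\,x^m\,\E(y^c)^{-\sigma}=
\begin{cases}x^m&\text{if }\pair mc=0,\\ x^m+x^{m+Bc}&\text{if }\pair mc=-\sigma.\end{cases}
\end{equation}

Let $T'$ be the cluster-tilting module with $T'_k=\Sigma T_k$ for $k\le n$. It is reachable \cite[Section 13]{GLS2}. The cone $C(T)$ is the positive orthant, and $C(T')$ is the negative orthant. Fix a sequence of $l$ mutations from $T$ to $T'$. Let $c_j\in\N^n$ be the primitive normal to the facet crossed at step $j$. Put $\sigma_j=1$ if the step goes from $\pair\theta{c_j}>0$ to $\pair\theta{c_j}<0$, and $\sigma_j=-1$ otherwise. Define
$$\D=\E(y^{c_1})^{\sigma_1}\cdots\E(y^{c_l})^{\sigma_l}.$$

Let $x'^m$ and $B'$ be the monomials and the exchange matrix of the seed $T'$. Let $G$ be the matrix with columns $g(T'_k)$. It is invertible over $\Z$, and $\pair{Gm}e=-\pair me$. We need two standard formulas:
\begin{equation}\label{e-sep}
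x'^m=\D\,x^{Gm}\,\D^{-1},\qquad GB'=-B .
\end{equation}
The second is the identity $GB'=BC$ of \cite{FZ}, in which the matrix $C$ of $c$-vectors is the inverse transpose of the mutable block of $G$ \cite{NZ}. The first is the Fock--Goncharov decomposition of quantum mutations \cite{FG,Kel}. In our normalization it follows from \eqref{e-step} by induction along the sequence. Indeed, at step $j$ the two terms of the exchange relation correspond to $x^m$ and $x^{m+Bc_j}$, where $m$ is the index of the new summand. One has $\pair m{c_j}=-\sigma_j$, and the indices of the other summands pair to zero with $c_j$.

Put $\xi^m=x'^{\,G^{-1}m}$. Then $\xi^m$ is $x^m$ times a series in $y$ with constant term $1$. For generic $q$ this follows from \eqref{e-sep}, and at $q=1$ from \eqref{e-cc}.

\begin{lem}\label{l-two}
Let $f$ be tight in the seeds $T$ and $T'$, with degree $g$ in the first of them. Then
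\begin{equation}\label{e-two}
f=a_0x^g+\sum_{\pair ge<0}a_ex^{g+Be}=a_0\xi^g+\sum_{\pair ge>0}a'_e\,\xi^{g+Be},
\end{equation}
where both sums are finite and run over $e\in\N^n$. Such an $f$ is determined by $g$ and $a_0$. Both statements hold for generic $q$ and at $q=1$.
\end{lem}

\begin{proof}
The first expansion is the condition at $g$ in the seed $T$. In the seed $T'$ use the condition at $g^*$. We have $x'^{\,g^*-B'e}=\xi^{Gg^*+Be}$ and $\pair{Gg^*}e=-\pair{g^*}e$. Comparing the lowest terms of the two expansions shows that $Gg^*=g$ and that the leading coefficients agree.

Suppose that two elements with the same $g$ and $a_0$ have nonzero difference. In its expansion in the $\xi^{g+Be}$, choose a term with $|e|$ minimal. Then $x^{g+Be}$ occurs in the other expansion. So $\pair ge$ is both positive and negative, which is impossible.
\end{proof}

\head{Character sums.}
We need to know that $\D$ detects every semistable $J$-module. Euler characteristics are not enough for this, since a nonempty moduli space can have Euler characteristic zero. We count points instead.

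By \cite[Theorem 6.6]{BIRSm}, $J$ is the completed Jacobian algebra of a quiver $Q$ with a potential $W$. We orient $Q$ so that $J$-modules are representations of $Q$. Applying \eqref{e-cc} to the mutation of $T_k$ gives
$$b_{jk}=\#(k\to j)-\#(j\to k)\qquad(j,k\le n).$$

The vertices of $Q$ are coloured by $I$. Choose an acyclic orientation of $\Gamma$. Then $Q$ has three kinds of arrows: those joining consecutive vertices of one colour, all in the same direction; those lying over an arrow of $\Gamma$; and those lying over a reversed arrow. The potential is a sum of cycles with coefficients $\pm1$, each containing exactly one arrow of the third kind. As in \cite{ART}, give the arrows of the third kind weight $1$ and the others weight $0$. Thus
\begin{equation}\label{e-cut}
\text{$W$ has weight $1$, and $Q$ has no cycle of weight $0$.}
\end{equation}
The uncompleted Jacobian algebra then has finite-dimensional weight spaces, and $J$ is their product. Since $J$ is finite-dimensional, the two algebras coincide.

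Let $\F$ be a finite field and $\psi$ a nontrivial additive character of $\F$. Whenever we count over $\F$, we specialize $v$ to the positive number $|\F|^{1/2}$.

\begin{lem}\label{l-sum}
Let $\cM$ be a smooth quasi-projective variety over $\F$ of pure dimension, with a $\Gm$-action such that $\lim_{t\to0}t\cdot p$ exists for every point $p$. Let $W$ be a function on $\cM$ with $W(t\cdot p)=tW(p)$, and let $\cZ$ be its critical scheme. Put
$$\mu=v^{-\dim\cM}\sum_{p\in\cM(\F)}\psi(W(p)).$$
Then $\mu=0$ if $\cZ(\F)$ is empty, and $\mu>0$ otherwise. If $\cZ$ is smooth of pure dimension, then $\mu=v^{-\dim\cZ}|\cZ(\F)|$.
\end{lem}

\begin{proof}
Group the points $p$ according to their limit $z$, which is a fixed $\F$-point. By the Bia\l ynicki-Birula theorem \cite{BB,Hes}, the variety of points with limit $z$ is equivariantly isomorphic to the part $(T_z\cM)^{>0}$ of the tangent space with positive weights. A polynomial of weight one on this space is linear, so $W$ restricts to $dW_z$. The form $dW_z$ vanishes on every weight space of weight other than $1$. The sum of $\psi(W)$ over these points is therefore $v^{2\dim(T_z\cM)^{>0}}$ if $z\in\cZ$, and zero otherwise. Hence
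$$\mu=\sum_{z\in\cZ^{\Gm}(\F)}v^{\dim(T_z\cM)^{>0}-\dim(T_z\cM)^{\le0}} .$$
Every term is positive, and the limit of a point of $\cZ(\F)$ lies in $\cZ^{\Gm}(\F)$. This proves the first statement.

The Hessian of $W$ is a nondegenerate form on $T_z\cM/T_z\cZ$, and it pairs weight $k$ with weight $1-k$. So we may replace $T_z\cM$ by $T_z\cZ$ in the last sum. If $\cZ$ is smooth, the result is the sum obtained from the zero function on $\cZ$, which equals $v^{-\dim\cZ}|\cZ(\F)|$.
\end{proof}

Torus actions that scale a potential are used in a similar way in \cite{BBS,DMSS}. What matters here is that the terms cannot cancel.

Let $(e,e')=\sum_ke_ke'_k-\sum_{j\to k}e_je'_k$ be the Euler form of $Q$. Then
$$y^ey^{e'}=v^{(e',e)-(e,e')}y^{e+e'}.$$
Consider all representations $V$ of $Q$ over $\F$, with no relations imposed, and let $W(V)$ be the trace of $W$ on $V$. For functions $a,b$ on isomorphism classes put
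\begin{gather*}
(a*b)(V)=\sum_{V'\subset V}a(V/V')\,b(V'),\\
\int a=\sum_{[V]}\frac{a(V)\,\psi(W(V))}{|\Aut V|}\,v^{(\dv V,\dv V)}\,y^{\dv V}.
\end{gather*}
Then
\begin{equation}\label{e-int}
\int a*b=\int a\cdot\int b .
\end{equation}
Without the factor $\psi(W(V))$ this is Reineke's integration map \cite{Rei}. The factor can be included because $W(V)=W(V')+W(V/V')$; compare \cite{Fei}.

Put $\A=\int1$. For each $\theta$, a representation has a unique filtration $V_1\subset V_2\subset V$ such that $\theta$ is positive on the nonzero quotients of $V_1$, the quotient $V_2/V_1$ is $\theta$-semistable, and $\theta$ is negative on the nonzero subrepresentations of $V/V_2$. By \eqref{e-int} and the uniqueness in \eqref{e-factor},
$$\A^0_\theta=\int 1_\theta,$$
where $1_\theta$ is the characteristic function of the $\theta$-semistable representations.

Following Engel and Reineke \cite{ER}, call $(V,s)$ a \emph{stable pair} if $V$ is $\theta$-semistable and $s\in\bigoplus_kV_k$ lies in no proper $\theta$-semistable subrepresentation. Fix a dimension vector $e$ with $\pair\theta e=0$. The notion depends only on the signs of $\pair\theta{e'}$ for $0\le e'\le e$, so we may take $\theta$ integral.

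View $(V,s)$ as a representation of $Q$ with an added source of dimension one. Give a subrepresentation of dimension vector $(e',\delta)$, where $\delta\in\{0,1\}$, the weight
$$(|e|+1)\pair\theta{e'}-|e'|+\delta|e| .$$
For this weight, semistability and stability both mean that $(V,s)$ is a stable pair. The group $GL_e=\prod_kGL_{e_k}$ acts freely on the stable pairs. By \cite{King}, the quotient $\cM_{\theta,e}$ is smooth of dimension $|e|-(e,e)$, if nonempty, and is projective over the affine quotient.

Let $\Gm$ scale the arrows according to their weights. By \eqref{e-cut}, the only invariant functions of weight zero are the constants. So $\Gm$ contracts the affine quotient to a point, and all limits exist in $\cM_{\theta,e}$ by properness. Thus Lemma~\ref{l-sum} applies to the function $W(V)$ and gives a number $\mu_{\theta,e}$. The critical scheme $\cZ_{\theta,e}$ is cut out by the Jacobian relations on $V$.

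Let $b(V)$ be the number of vectors $s$ for which $(V,s)$ is a stable pair. Each vector of a semistable representation lies in a unique smallest semistable subrepresentation. Hence $(1_\theta*b)(V)=v^{2\dim V}1_\theta(V)$. Stability is unchanged by extending $\F$, and by Lang's theorem the points of $\cM_{\theta,e}(\F)$ are the isomorphism classes of stable pairs over $\F$. Therefore \eqref{e-int} gives
\begin{equation}\label{e-framed}
\A^0_\theta(v^2y)=\A^0_\theta(y)\cdot\sum_ev^{|e|}\mu_{\theta,e}\,y^e,
\end{equation}
where on the left each $y^e$ is multiplied by $v^{2|e|}$. By induction on $|e|$, this equation determines $\A^0_\theta$ from the numbers $\mu_{\theta,e}$.

\begin{prop}\label{p-walls}
If $J$ has a nonzero $\eta$-semistable module, then $\D^0_\eta\ne1$.
\end{prop}

\begin{proof}
Choose such a module $V_0$ of minimal dimension, and work modulo the monomials $y^e$ with $|e|>\dim V_0$. Any nonzero vector of $V_0$ makes it a stable pair. Over $\C$ we then know three things.
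\begin{itemize}
\item[(i)] The scheme $\cZ_{\eta,\dv V_0}$ has a rational point.
\item[(ii)] If $\theta$ is interior to a cone of our mutation sequence, then $\cZ_{\theta,e}$ is empty for $e\ne0$.
\item[(iii)] If $\theta$ is in the relative interior of the facet crossed at step $j$, then $\cZ_{\theta,e}$ is empty unless $e=kc_j$. In that case it is the Grassmannian $\Gr(k,|c_j|)$.
\end{itemize}
Statements (ii) and (iii) follow from Proposition~\ref{p-cones}. In (iii) the only semistable module of dimension vector $kc_j$ is $S\otimes\C^k$. It has no self-extensions, so its orbit is a reduced open subscheme of the scheme of modules. The admissible vectors $s$ are the surjections $S^*\to\C^k$, and they are taken modulo $\Aut(S\otimes\C^k)=GL_k$.

Before we divide by $GL_e$, the stable pairs satisfying the Jacobian relations form a scheme of finite type over $\Z$. Only finitely many such schemes occur for $|e|\le\dim V_0$. Statements (i)--(iii) say that certain of them have a rational point, are empty, or are $GL_e$-torsors over Grassmannians. These statements hold over some finitely generated subring of $\C$, and so over a finite residue field $\F$ of that subring. Form $\A$ using this field.

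By Lemma~\ref{l-sum} and \eqref{e-framed}, statement (i) gives $\A^0_\eta\ne1$, and in case (ii) we get $\A^0_\theta=1$. In case (iii) put $z=y^{c_j}$ and $d=|c_j|$. By the $q$-binomial theorem, the sum in \eqref{e-framed} is
$$\sum_kv^{k^2}\,|\Gr(k,d)(\F)|\,z^k=\prod_{i=0}^{d-1}(1+v^{2i+1}z)=\E(z)^{-1}\E(v^{2d}z).$$
Hence $\A^0_\theta=\E(y^{c_j})$.

Now move $\theta$ from the positive orthant to the negative orthant through the cones of the mutation sequence, crossing each facet in its relative interior. For $\theta'$ near $\theta$, uniqueness in \eqref{e-factor} gives
$$\A^-_{\theta'}=\A^-_\theta\cdot(\A^0_\theta)^-_{\theta'} .$$
So $\A^-_\theta$ is constant inside each cone, and at step $j$ it is multiplied on the right by $\E(y^{c_j})^{\sigma_j}$. It equals $1$ at the start and $\A$ at the end. Thus $\A$ is the specialization of $\D$, to the order considered. Then $\D^0_\eta$ specializes to $\A^0_\eta$, which is not $1$.
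\end{proof}

Equalities between a counting series such as $\A$ and a product of dilogarithms such as $\D$ are familiar from Donaldson--Thomas theory; see \cite{Kel,Nag}, and \cite{Br,Qin} for the version with Euler characteristics. We included a proof because we need it for the same sums to which Lemma~\ref{l-sum} applies.

\head{From real modules to rigid modules.}
We can now combine the two descriptions of the cluster algebra.

\begin{thm}\label{t-main}
Let $M\in\cR_w$ be a real simple module. Then the component $Z_M$ contains a rigid module $X_M\in\cC_w$, and
$$\ch M=\varphi_{X_M}=\rho_{Z_M}.$$
In types $A$, $D$ and $E$ this applies to every real element of the dual canonical basis.
\end{thm}

\begin{proof}
By Lemma~\ref{l-real}, the element $f=[M]$ has the two expansions \eqref{e-two}. Multiply it by a power of $q^{1/2}$ so that $a_0=1$, and put $\theta=\bar g$. Let $f'=x^g+\sum a'_ex^{g+Be}$. Then $f=\D f'\D^{-1}$ by \eqref{e-sep}, so
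$$(\D^-_\theta)^{-1}f\,\D^-_\theta=(\D^0_\theta\D^+_\theta)\,f'\,(\D^0_\theta\D^+_\theta)^{-1}.$$
Apart from $x^g$, the left side contains only terms $x^{g+Be}$ with $\pair\theta e<0$. The right side contains only terms with $\pair\theta e\ge0$. Both sides therefore equal $x^g$, and
\begin{equation}\label{e-conj}
f\,\D^-_\theta=\D^-_\theta\,x^g .
\end{equation}

Let $E$ be the finite set of nonzero $e$ with $a_e\ne0$, and write $\D^-_\theta=\sum d_ey^e$. Comparing coefficients in \eqref{e-conj} expresses $(1-v^{2\pair\theta e})d_e$ as a linear combination of the $d_{e-e'}$ with $e'\in E$. If $e\ne0$ and $d_e\ne0$, then $\pair\theta e<0$, so one of these $d_{e-e'}$ is nonzero. By induction on $|e|$, every exponent of $\D^-_\theta$ is a sum of elements of $E$.

Choose $\varepsilon>0$ such that $\varepsilon|e|\le1$ for all $e\in E$, and let $\eta$ be any point of the open cube $\theta+(0,\varepsilon)^n$. Since $\pair\theta e\le-1$ on $E$, the functional $\eta$ is negative on $E$. It is then negative on all nonzero exponents of $\D^-_\theta$. It is also positive on all nonzero exponents of $\D^0_\theta\D^+_\theta$. By uniqueness in \eqref{e-factor}, $\D^0_\eta=1$.

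By Proposition~\ref{p-walls}, there are no nonzero $\eta$-semistable $J$-modules for $\eta$ in the cube. By Proposition~\ref{p-cones}(a), the cube lies in some cone $C(U)$, and so does its vertex $\theta$. The generators of $C(U)$ form a basis of $\Z^n$. Hence $\theta=\bar g(X)$ for a module $X\in\operatorname{add}U$, which is rigid.

The vectors $g$ and $g(X)$ differ only in the frozen coordinates. Choose projective-injective modules $P,P'\in\cC_w$ with $g+g(P)=g(X\oplus P')$. By Lemmas~\ref{l-real} and~\ref{l-rigid}, both $\varphi_P\ch M$ and $\varphi_{X\oplus P'}$ are tight in all seeds. They have the same degree, and both have leading coefficient $1$. Lemma~\ref{l-two} gives
\begin{equation}\label{e-frozen}
\varphi_P\ch M=\varphi_{X\oplus P'} .
\end{equation}

It remains to cancel $P$. If the generic module of a component $Z$ lies in $\cC_w$, then it has no extensions with $P$. So the closure $\overline{Z\oplus P}$ of the set of direct sums is again a component, and $\varphi_P\rho_Z=\rho_{\overline{Z\oplus P}}$ \cite{GLS1}. Thus multiplication by $\varphi_P$ maps the basis $\{\rho_Z\}$ of the specialization of $A_w$ injectively into itself. The right side of \eqref{e-frozen} is a basis element. It follows that $\ch M=\rho_Z$ for a single $Z$, necessarily $Z_M$, and that the orbit of $X\oplus P'$ is open in $\overline{Z\oplus P}$. A generic module $X_M$ of $Z$ then satisfies $X_M\oplus P\cong X\oplus P'$, so it is rigid.
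\end{proof}

In particular, real elements of the dual canonical basis of $A_w$ specialize to elements of the dual semicanonical basis. The converse implication in the conjecture, from rigid to real, is not treated here. Outside finite type, we also make no claim about real modules that lie in no $\cR_w$.

\head{Products of real modules.}
The criterion of Geiss and Schr\"oer holds in both directions when the two factors are real.

\begin{cor}
Let $M,N\in\cR_w$ be real. Then $M\circ N$ is simple if and only if $\Ext^1_\Pi(X_M,X_N)=0$.
\end{cor}

\begin{proof}
Write $X=X_M$ and $Y=X_N$. Suppose that $\Ext^1_\Pi(X,Y)=0$. Then $X\oplus Y$ is rigid, so $\ch(M\circ N)=\varphi_{X\oplus Y}$ has the expansions \eqref{e-two} with $a_0=1$. Let $S$ be a composition factor of $M\circ N$. By nonnegativity, the two expansions of $\ch S$ use only terms that occur in \eqref{e-two}. A term of the second expansion with $|e|$ minimal also occurs in the first, which forces $e=0$. Each composition factor thus contributes at least $1$ to $a_0$, and there is only one.

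Conversely, suppose that $M$ and $N$ commute. Then $M^{\circ k}\circ N$ is real for all $k$, so $\varphi_X^k\varphi_Y$ is tight of degree $kg(X)+g(Y)$. Let $e\ne0$ occur in \eqref{e-cc} for $Y$. By nonnegativity it occurs in the product, so $\pair{kg(X)+g(Y)}e<0$ for all $k$. Hence $\pair{g(X)}e\le0$.

The submodules of $H\Sigma Y$ on which $g(X)$ attains its maximum are closed under intersection. The smallest of them is the only submodule with its dimension vector, so that vector occurs in \eqref{e-cc}. Therefore $g(X)\le0$ on all submodules of $H\Sigma Y$. By Lemma~\ref{l-rigid}, every map $HX\to H\Sigma Y$ has zero image. The same holds with $X$ and $Y$ exchanged, and \eqref{e-ext} finishes the proof.
\end{proof}

\head{Cluster monomials.}
It is conjectured that the real modules of $\cR_w$ are exactly the cluster monomials. Cluster monomials are real by Proposition~\ref{p-monoidal}, and Sakamoto \cite{Sak} proved the converse in acyclic type. Theorem~\ref{t-main} reduces the general case to a question about $\Pi$-modules.

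\begin{cor}
If every cluster-tilting module of $\cC_w$ is reachable, then every real module of $\cR_w$ is a cluster monomial. In particular, in types $A_5$ and $D_4$ the real elements of the dual canonical basis are exactly the cluster monomials.
\end{cor}

\begin{proof}
The rigid module $X_M$ lies in $\operatorname{add}U$ for some cluster-tilting module $U$. If $U$ is reachable, then $\ch M=\ch L^a$ for a monomial in the seed $U$, so $M\cong L^a$.

Distinct cones $C(U)$ have disjoint interiors, so the hypothesis holds whenever the reachable cones are dense in $\R^n$. For the longest element in types $A_5$ and $D_4$, the cluster types are $E_8^{(1,1)}$ and $E_6^{(1,1)}$ \cite{GLS1}. For these two types the density is proved in \cite{PY}.
\end{proof}

\head{The general linear group.}
Let $K$ be a non-archimedean local field, and fix a cuspidal line. The irreducible smooth complex representations of the groups $GL_m(K)$ supported on this line are indexed by multisegments $\mathfrak m$. Their Grothendieck ring under parabolic induction is the integral form of $U(\mathfrak n)^*$ in type $A_\infty$, and the irreducible representations give the dual canonical basis at $q=1$; see \cite{LNT,LM}. The component attached to $\mathfrak m$ is the closure of the conormal bundle to the corresponding orbit of quiver representations. A multisegment involves only finitely many vertices, so Theorem~\ref{t-main} applies.

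\begin{cor}
Let $\pi$ be the irreducible representation with multisegment $\mathfrak m$. If $\pi\times\pi$ is irreducible, then the component attached to $\mathfrak m$ has an open orbit.
\end{cor}

Lapid and M\'\i nguez \cite{LM} proved this, together with the converse, for regular multisegments.

\end{document}
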